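# The vacuum boundary and sharp Barenblatt asymptotics for entropy solutions of the damped Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional isentropic Euler equations with friction, for every $\gamma>1$ and arbitrary bounded, compactly supported data. For every entropy solution we prove three things. The density decays uniformly at the optimal rate. The distance between the vacuum boundary and that of a translated Barenblatt solution tends to zero. The $L^1$ distance between the two densities is $c_*t^{-1}\log t+O(t^{-1})$, with an explicit $c_*>0$. The starting point is the barrier method that Choi and Lee developed for Carleman's kinetic model.

## 1. Introduction

Let $\gamma>1$, $\theta=\frac{\gamma-1}2$ and $\alpha=\frac1{\gamma+1}$. Consider, for $x\in\mathbb R$ and $t>0$,
$$\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+p(\rho))_x=-\rho u,\qquad p(\rho)=\frac{\theta^2}{\gamma}\rho^\gamma .\tag{1.1}$$
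Other pressure and friction constants reduce to these by rescaling. The data $\rho_0\ge0$ and $u_0$ are bounded, and $M=\int\rho_0\in(0,\infty)$.

Darcy's law $\rho u=-p_x$ turns (1.1) into the porous medium equation $\rho_t=p(\rho)_{xx}$. Its Barenblatt solution of mass $M$ is $B_{L(t)}$, where
$$B_R(x)=\frac1R\,b\Big(\frac xR\Big),\qquad b(y)=b_0(1-y^2)_+^{1/(\gamma-1)},\qquad \int b=M,\qquad L(t)=\big((\gamma+1)\theta b_0^{\gamma-1}t\big)^\alpha .$$
Liu [10] found explicit solutions of (1.1) that agree with it up to an error of order $t^{-1}\log t$. He asked whether this asymptotic equivalence holds for general solutions.

### Known results

*Large entropy solutions.* Huang, Marcati and Pan [6] proved convergence in $L^2$ or $L^\gamma$. The known $L^1$ estimates have the form $\|\rho-B_L\|_1\le C_\varepsilon t^{-k+\varepsilon}$:

| Authors | Range | $k$ |
|---|---|---|
| Huang–Pan–Wang [8] | $1<\gamma<3$ | $\frac1{4(\gamma+1)}$ |
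| Geng–Huang [4] | $\gamma\ge2$ | $\frac1{(\gamma+1)^2}$ |
| J.-R. Luo–Xiao [11, 12] | $\gamma>1$ | $\frac\gamma{2(\gamma+1)^2}$ |

All these exponents are below $1/8$. The tail assumption in these papers is weaker than ours: the primitive of the initial perturbation lies in $L^2$. To my knowledge, no better rate was known for compactly supported data, and neither was decay in $L^\infty$ or the asymptotic position of the vacuum boundary.

*Small smooth solutions.* T. Luo and Zeng [13] treated small smooth perturbations of the Barenblatt solution. In that class, Zeng [15] proved that the boundaries are $x_*\pm L(t)+O((\log t)^{-q})$ for every $q$, where
$$x_*=\frac1M\int(x+u_0)\rho_0\,dx .$$
Both papers remark that the interface "cannot be traced in the framework of $L^\infty$-weak solutions". For the porous medium equation itself, the interface asymptotics are due to Vázquez [16].

### New results

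Entropy solutions are defined in Section 2. Let $[x_-(t),x_+(t)]$ be the convex hull of the essential support of $\rho(t)$. Define the mass label $y(t,x)\in[-1,1]$ by
$$\int_{-1}^{y(t,x)}b=\int_{-\infty}^x\rho(t,\cdot).\tag{1.2}$$

**Theorem 1.** *Let $\gamma>1$, let $\rho_0$ have compact support, and let $(\rho,u)$ be any entropy solution. The following hold for almost every $t\ge2$, with constants independent of $t$.*

**(a)** *We have $\|\rho(t)\|_\infty\le Ct^{-\alpha}$, $\|u(t)\|_\infty\le Ct^{\alpha-1/2}$ and $|x_\pm(t)|\le Ct^\alpha$.*

**(b)** *For every $\varepsilon>0$,*
$$\big|x_\pm(t)-x_*\mp L(t)\big|\le C_\varepsilon\, t^{-\frac{\gamma-1}{2(\gamma+1)}+\varepsilon}.$$
*The same bound holds for $|x-x_*-L(t)y(t,x)|$, uniformly on $[x_-(t),x_+(t)]$. Hence it also holds for the length of every vacuum interval inside the gas.*

**(c)** *With $c_*=4\gamma\alpha^2\max_y yb(y)$,*
$$\|\rho(t)-B_{L(t)}(\cdot-x_*)\|_{1}=c_*\frac{\log t}t+O\Big(\frac1t\Big).$$

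**(d)** *Darcy's law holds in the form $\int\rho\,|u-\alpha(x-x_*)/t|^2dx\le Ct^{2\alpha-3}$.*

**Theorem 2.** *Suppose only that $\int x^2\rho_0<\infty$, instead of compact support. Then every entropy solution satisfies $\|\rho(t)-B_{L(t)}\|_1\le Ct^{-1/(\gamma+1)}$ for almost every $t\ge2$.*

No smallness or regularity is assumed. The density bound in (a) is optimal, because mass $M$ occupies an interval of length $O(t^\alpha)$. The rate in Theorem 2 is optimal, because (c) gives $\|\rho-B_L\|_1\sim2b_0|x_*|/L(t)$ whenever $x_*\neq0$. Part (c) shows that Liu's error $t^{-1}\log t$ is exact for every compactly supported solution. We do not claim that the exponent in (b) is optimal, and we prove no pointwise lower bound on the density.

### Method

Choi and Lee [2] take a strict sub- or supersolution of a limiting diffusion equation and correct it by an asymptotic expansion. The strictness absorbs the remaining errors. Comparison and finite propagation speed for their semilinear hyperbolic system then give pointwise bounds.

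We carry this scheme over to (1.1), which is quasilinear and has shocks and vacuum. Section 2 proves a comparison principle in which states are ordered by inclusion of the intervals between their Riemann invariants. Section 3 builds the barrier and proves (a). Constant invariant regions for (1.1) appear in [8], and Tsuge [14] used space-dependent ones to construct nozzle flows.

We combine (a) with two further tools. The first is a relative energy in mass coordinates, whose quadratic version is related to the functionals in [1, 13, 15]. The second is a De Giorgi iteration. For a different use of De Giorgi's method, at $\gamma=3$, see [5].

## 2. A comparison principle

We use the weak entropies of Lions, Perthame and Tadmor [9]. Let $\nu$ be the probability measure on $[-1,1]$ proportional to $(1-s^2)^{\frac{3-\gamma}{2(\gamma-1)}}ds$. It satisfies $\int s^2d\nu=\theta/\gamma$. Write
$$c=\rho^\theta,\qquad \xi=u+cs,\qquad a=u+\theta cs=\theta\xi+(1-\theta)u,\qquad\langle f\rangle=\rho\int f\,d\nu(s).$$

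An *entropy solution* is a pair $\rho\ge0$, $u$, bounded on each strip $[0,T]\times\mathbb R$, such that for every convex $g\in C^2(\mathbb R)$,
$$\partial_t\langle g(\xi)\rangle+\partial_x\langle ag(\xi)\rangle\le-u\langle g'(\xi)\rangle .\tag{2.1}$$
This is understood against nonnegative test functions on $[0,\infty)\times\mathbb R$, with the initial term given by $(\rho_0,u_0)$. Affine $g$ give (1.1). We set $u=0$ where $\rho=0$. This is the standard notion, used for instance in [12]. For existence by compensated compactness see [3, 7].

Since $u$ is bounded on strips, mass travels at finite speed. So mass is conserved, and compact support and finiteness of the second moment persist.

Call $t$ *regular* if it is a Lebesgue point of $t\mapsto(\rho,\rho u)(t)\in L^1$. Inequality (2.1) can be restarted at any regular time. Differential inequalities in $t$ are meant in distributions, and estimates hold for almost every $t$.

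The class of entropy solutions is invariant under translation, reflection and the scaling
$$(\rho,u)\mapsto\big(A^{-1/\theta}\rho(t,Ax),\,A^{-1}u(t,Ax)\big).\tag{2.2}$$

For a function $\varphi(t,x,\xi)$, put
$$\mathcal L\varphi=\varphi_t+(\theta\xi+(1-\theta)u)\varphi_x-u\varphi_\xi .$$

**Lemma 3.** *If $\varphi\in C^1$ is convex in $\xi$, then $\partial_t\langle\varphi\rangle+\partial_x\langle a\varphi\rangle\le\langle\mathcal L\varphi\rangle$.*

*Proof.* By mollification we may assume that $\varphi$ is smooth. On a given strip we have $|\xi|<k_0$ for some $k_0$, and
$$\varphi(t,x,\xi)=\varphi(t,x,-k_0)+\varphi_\xi(t,x,-k_0)(\xi+k_0)+\int_{-k_0}^{k_0}\varphi_{\xi\xi}(t,x,k)(\xi-k)_+\,dk .$$
Relation (2.1) is an equality for affine $g$. It extends to $g=(\xi-k)_+$ by approximation, since $\nu$ has no atoms. Multiply these relations by the corresponding coefficients, use $\varphi_{\xi\xi}\ge0$, and add. ∎

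Call $\Phi(t,x,\xi)\in C^1$ a *barrier* if it is convex in $\xi$ and has the following property for all $(t,x)$, $u\in\mathbb R$ and $c\ge0$:

> If $\Phi(t,x,\cdot)\le0$ on $[u-c,u+c]$, then $\mathcal L\Phi<0$ at every zero of $\Phi(t,x,\cdot)$ in that interval.

A solution is *confined by $\Phi$* at time $t$ if $\Phi(t,x,\cdot)\le0$ on $[u-\rho^\theta,u+\rho^\theta]$ for almost every $x$ with $\rho>0$.

**Proposition 4.** *An entropy solution with compactly supported data that is confined by a barrier at $t=0$ remains confined.*

*Proof.* On a bounded time interval, the relevant values of $(t,x,u,c,s)$ lie in a compact box. Put $\Delta=\max_{|s|\le1}\Phi(t,x,u+cs)$. On the compact subset $\{\Phi\ge0,\ \mathcal L\Phi\ge0\}$ of the box, the barrier property gives $\Delta>0$. Hence $\Delta\ge\delta$ there, for some $\delta>0$.

Where $\Delta<\delta$, it follows that $\langle\Phi_+\mathcal L\Phi\rangle\le0$. Where $\Delta\ge\delta$, the integral $\int\Phi_+^2d\nu$ has a positive lower bound, by compactness and because $\nu$ has full support. Since $\Phi_+\mathcal L\Phi$ is bounded, in both cases
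$$\langle\mathcal L(\Phi_+^2)\rangle\le C\langle\Phi_+^2\rangle.$$
Lemma 3 and Gronwall's inequality give $\int\langle\Phi_+^2\rangle dx=0$. ∎

## 3. The barrier: proof of Theorem 1(a)

In the variable $P=\rho^{\gamma-1}$, the porous medium equation reads $\mathcal NP=0$, where
$$\mathcal NP=P_t-\tfrac\theta2P_x^2-\theta^2PP_{xx}.$$
We correct a supersolution by its Darcy velocity.

**Lemma 5.** *Let $P(t,x)$ be smooth and let $U=-\frac\theta2P_x$. Suppose that on $\{P\ge0\}$ we have $|(1-\theta)U_x|\le\frac14$ and*
$$\mathcal NP>2\sqrt P\,|U_t+UU_x|+\big(\tfrac12(1-\theta)^2P_x^2-P\big)_+ .\tag{3.1}$$
*Then $\Phi=(\xi-U)^2-P$ is a barrier.*

*Proof.* Let $\xi$ be a zero as in the definition, and put $\zeta=\xi-U$. Then $\zeta^2=P$. The reflected point $2u-\xi$ also lies in $[u-c,u+c]$, so $|2(u-U)-\zeta|\le|\zeta|$. Thus $u-U=\beta\zeta$ with $0\le\beta\le1$. Direct computation gives
$$-\mathcal L\Phi=\mathcal NP+2\zeta(U_t+UU_x)+\beta\big[2P(1+(1-\theta)U_x)+(1-\theta)\zeta P_x\big].$$
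The bracket is at least $P-\frac12(1-\theta)^2P_x^2$. ∎

The last term in (3.1) requires us to flatten the Barenblatt parabola near its edge. We do this in a shrinking layer, so that the decay rate is preserved.

Fix $\sigma>0$ with $\sigma\le\min(\frac14,\frac1\gamma)$ and $64(1-\theta)^2\sigma\le\theta$. Choose $f\in C^\infty(\mathbb R)$ with $f(s)=s-s^{1-\sigma}$ for $s\ge\frac12$ and $f<0$ on $(-\infty,1)$. For $t\ge1$ set
$$w=xt^{-\alpha},\qquad z=2-t^{-\sigma/4}-w^2,\qquad P=\frac\alpha\theta\,t^{2\alpha-3/2}f(\sqrt t\,z).$$

**Lemma 6.** *This $P$ satisfies the hypotheses of Lemma 5 for $t\ge T_0(\gamma)$.*

*Proof.* On $\{P\ge0\}$ we have $t^{-1/2}\le z\le2$ and $w^2\le2$. Put $\chi=(\sqrt tz)^{-\sigma}$, so that $\frac12t^{-\sigma/2}\le\chi\le1$. Then
$$P=t^{2\alpha-1}\Pi(t,w),\qquad\Pi=\frac\alpha\theta z(1-\chi),\qquad\Pi_w=-\frac{2\alpha}\theta w\big(1-(1-\sigma)\chi\big).$$
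Let $j=\alpha w+\frac\theta2\Pi_w=\alpha(1-\sigma)w\chi$. Using $1-2\alpha=2\theta\alpha$, we find
$$\begin{aligned}t^{2-2\alpha}\mathcal NP&=t\Pi_t-j\Pi_w-2\theta\Pi j_w\\&=t\Pi_t+2\alpha^2(1-\sigma)\chi\Big[w^2\Big\{(1-\chi)\Big(\frac1\theta-2\sigma\Big)+\frac{\sigma\chi}\theta\Big\}-(1-\chi)z\Big].\end{aligned}$$
The expression in braces is at least $\sigma/\theta$, because $\sigma\le1/\gamma$. Moreover,
$$w^2\ge1-z,\qquad\chi z\le2t^{-\sigma/2},\qquad t\Pi_t\ge\frac{\alpha\sigma^2}{4\theta}t^{-\sigma/4}.$$
For large $t$ the term $t\Pi_t$ absorbs the multiples of $\chi z$, and so
$$\mathcal NP\ge\frac{\alpha^2\sigma}\theta\,\chi\,t^{2\alpha-2}.\tag{3.2}$$

Next, $U=\alpha t^{\alpha-1}w(1-(1-\sigma)\chi)$. Hence $|U_x|\le C/(tz)\le Ct^{-1/2}$ and $|U_t+UU_x|\le Ct^{\alpha-2}/z$. It follows that
$$\sqrt P\,|U_t+UU_x|\le Ct^{2\alpha-2}(tz)^{-1/2}\le Ct^{2\alpha-2-1/4}.$$
This is $o(\mathcal NP)$ uniformly, by (3.2) and the lower bound on $\chi$.

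It remains to bound the last term of (3.1). If $\chi\le1-\sigma$, then $P\ge\frac{\alpha\sigma}\theta t^{2\alpha-3/2}$ while $P_x^2\le Ct^{2\alpha-2}$. So the term vanishes for large $t$. If $\chi>1-\sigma$, then $0\le1-(1-\sigma)\chi\le2\sigma$, and
$$\tfrac12(1-\theta)^2P_x^2\le\frac{16(1-\theta)^2\alpha^2\sigma^2}{\theta^2}t^{2\alpha-2}\le\frac{\alpha^2\sigma}{4\theta}t^{2\alpha-2}\le\tfrac12\mathcal NP .\qquad∎$$

Thus $\Phi(T_0+t,x,\xi)$ is a barrier. At $t=0$ it is negative near $(x,\xi)=(0,0)$. After the scaling (2.2) with $A$ large, it therefore confines any given bounded, compactly supported data. By Proposition 4, almost everywhere on $\{\rho>0\}$,
$$|x|\le C(1+t)^\alpha,\qquad|u|+\rho^\theta\le C(1+t)^{\alpha-1/2}.\tag{3.3}$$
Since $\alpha-\frac12=-\theta\alpha$, this proves Theorem 1(a).

## 4. Relative energy in mass coordinates

### Normalizations

By (2.2) we may assume $\theta b_0^{\gamma-1}=\alpha$. Then $L=t^\alpha$ and
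$$p(b)=\frac{\theta\alpha}\gamma(1-y^2)b,\qquad \frac{d}{dy}p(b)=-\alpha yb.\tag{4.1}$$

The centre of mass $X(t)$ solves $\ddot X+\dot X=0$, so $X=x_*+O(e^{-t})$. Lemma 3 with $\varphi=g(\xi-\dot X)$ shows that $(\rho(t,x+X),\,u(t,x+X)-\dot X)$ is again an entropy solution, after resetting the velocity to zero on the vacuum. From now on we work with this solution, so that $\int x\rho=0$.

Liu's solution has density $B_{R(t)}$, where $\ddot R+\dot R=\alpha R^{-\gamma}$. For $S=R^{\gamma+1}$ this equation becomes
$$\ddot S=1-\dot S+\gamma\alpha\dot S^2/S .$$
Take $S(0)=4$ and $\dot S(0)=1$. The region $S\ge4$, $1\le\dot S\le2$ is invariant, and
$$\dot S(t)-1=\gamma\alpha\int_0^te^{t'-t}\,\frac{\dot S(t')^2}{S(t')}\,dt'.$$
This gives first $\dot S=1+O(1/t)$ and $S=t+O(\log t)$. Substituting back gives $\dot S=1+\gamma\alpha/t+O(t^{-2}\log t)$. Hence $S=t+\gamma\alpha\log t+O(1)$, and
$$\dot R>0,\qquad\log\frac RL=\gamma\alpha^2\frac{\log t}t+O\Big(\frac1t\Big),\qquad\frac{\dot R}R=\frac\alpha t+O\Big(\frac{\log t}{t^2}\Big).\tag{4.2}$$

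The function $yb(y)$ is unimodal on $[0,1]$. Let $y_0$ be its maximum point. Integrating $\|\partial_RB_R\|_1=4y_0b(y_0)/R$ gives
$$\|B_R-B_L\|_1\le4y_0b(y_0)\log(R/L).$$
Conversely, since the masses are equal,
$$\|B_R-B_L\|_1\ge2\int_{|x|<y_0L}(B_L-B_R)=4\int_{y_0L/R}^{y_0}b .$$
Together with (4.2), these bounds yield
$$\|B_R-B_L\|_1=c_*t^{-1}\log t+O(t^{-1}).\tag{4.3}$$

### Local identities

The right side of (1.2) is locally Lipschitz, with $x$-derivative $\rho$ and $t$-derivative $-\rho u$. Truncate $y$ at $\pm(1-\epsilon)$ and let $\epsilon\to0$, using $\int y_x\,dx\le2$. This shows that $y$ is continuous, belongs to $W^{1,1}_{\rm loc}$, and satisfies
$$b(y)y_x=\rho,\qquad y_t+uy_x=0 .$$
A balance law with bounded density and flux may be multiplied by a continuous $W^{1,1}_{\rm loc}$ function, as one sees by mollifying the multiplier. The same holds for inequalities if the multiplier is nonnegative. This justifies the computations below.

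Define
$$Y=x-Ry,\qquad\bar u=\dot Ry,\qquad v=u-\bar u,\qquad r=Ry_x,\qquad\bar p=R^{-\gamma}p(b(y)).$$
Writing $p=p(\rho)$, we have $p=r^\gamma\bar p$ and
$$Y_t+uY_x=v,\quad Y_x=1-r,\quad\bar p_x=-\alpha R^{-\gamma}\rho y,\quad r\bar p=\frac{\theta\alpha}\gamma R^{1-\gamma}(1-y^2)\rho.\tag{4.4}$$
Set
$$h=\bar p\,\frac{r^\gamma-1-\gamma(r-1)}{\gamma-1},\qquad\mathfrak d=\bar p\,(r^\gamma-1)(r-1),\qquad\mathcal E=\tfrac12\rho v^2+h .$$
By (4.4), $h$ is bounded and $\mathfrak d$ is integrable on strips. Also $0\le h\le\mathfrak d$, since
$$(\gamma-1)(\mathfrak d-h)=\bar p\,r\big[(\gamma-1)r^\gamma-\gamma r^{\gamma-1}+1\big]\ge0.$$

Write $\mathcal Tf=f_t+(uf)_x$.

**Lemma 7.** *We have*
$$\mathcal T(\rho v)+(p-\bar p)_x=-\rho v,\qquad\mathcal T\mathcal E+\big(v(p-\bar p)\big)_x\le-\rho v^2 .$$

*Proof.* The first relation follows from (1.1), (4.4) and the equation for $R$. For the second, let $\omega=\dot R/R$. Inequality (2.1) with $g=\xi^2/2$, together with (1.1) and (4.4), gives
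$$\begin{aligned}
\mathcal T\big(\tfrac12\rho u^2+\tfrac p{\gamma-1}\big)+(up)_x&\le-\rho u^2,\\
\mathcal T\big(\tfrac12\rho\bar u^2-\rho u\bar u\big)-(\bar up)_x&=\rho u\bar u-\rho v\ddot Ry-\omega rp,\\
\mathcal T\big(-\tfrac\gamma{\gamma-1}r\bar p\big)&=\gamma\omega r\bar p,\\
\mathcal T\bar p-(v\bar p)_x&=\omega(r-\gamma)\bar p+\rho v(\ddot R+\dot R)y .
\end{aligned}$$
The left sides add up to $\mathcal T\mathcal E+(v(p-\bar p))_x$. The right sides add up to
$$-\rho v^2-\omega\bar p\,[r^{\gamma+1}-(\gamma+1)r+\gamma]\le-\rho v^2.\qquad∎$$

Note that $(p-\bar p)Y_x=-\mathfrak d$. For smooth $\phi$ and smooth $\psi\ge0$, Lemma 7 therefore gives
$$\frac d{dt}\int\rho\big(\phi(Y)+\phi'(Y)v\big)=\int\phi''(Y)(\rho v^2-\mathfrak d),\tag{4.5}$$
$$\frac d{dt}\int\psi(Y)\mathcal E\le-\int\psi(Y)\rho v^2+\int\psi'(Y)\,v\,(\mathcal E-\mathfrak d).\tag{4.6}$$

### The quadratic functional

Put
$$I=\int\rho Y^2,\quad K=\int\rho v^2,\quad D=\int\mathfrak d,\quad E=\int\mathcal E,\quad F=I+2\int\rho Yv+4E .$$
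Then $F\ge I/2$. Taking $\phi=Y^2$ and $\psi=1$ gives
$$\dot E\le0,\qquad\dot F\le-2(K+D)\le-2E.\tag{4.7}$$
In particular,
$$I(t)+tE(t)\le3F(t/2)\le C.\tag{4.8}$$

**Lemma 8.** *For $t\ge1$, $\ \|\rho-B_R\|_1^2\le CR^{-2}(I+tE)$.*

*Proof.* Let $V=\alpha/(2S)$ and $\mathcal G[\rho]=\int\big(\frac{p(\rho)}{\gamma-1}+Vx^2\rho\big)$. By (4.4),
$$\int\bar p=-\int x\bar p_x=V\int\rho\,(x^2+R^2y^2-Y^2).$$
Since $\rho\,dx=b\,dy$, the integrals $\int\rho y^2$ and $\int r\bar p$ do not depend on $\rho$. So $\int h+VI-\mathcal G[\rho]$ does not depend on $\rho$ either. Evaluating it at $\rho=B_R$ gives
$$\int h+VI=\mathcal G[\rho]-\mathcal G[B_R].$$
The function $p'(B_R)/(\gamma-1)+Vx^2$ equals $VR^2$ on $[-R,R]$ and is larger outside. Equality of the masses, convexity and Taylor's formula thus give
$$\mathcal G[\rho]-\mathcal G[B_R]\ge C^{-1}\int_{\{\rho<B_R\}}B_R^{\gamma-2}(B_R-\rho)^2 .$$
We have $\|\rho-B_R\|_1=2\int(B_R-\rho)_+$. Also $\int_{-R}^RB_R^{2-\gamma}=CR^{\gamma-1}$, which is finite because $\frac{2-\gamma}{\gamma-1}>-1$. Cauchy–Schwarz now yields $\|\rho-B_R\|_1^2\le CR^{\gamma-1}(E+VI)$. Since $S\le Ct$, the lemma follows. ∎

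**Proof of Theorem 2.** Assume only a finite second moment. By (4.1), $p(b(y))\le\alpha\min(\int_{-\infty}^x\rho,\int_x^\infty\rho)$. Hence $(1+|x|)\bar p$ is integrable, locally uniformly in time. All densities and fluxes used for $\phi=Y^2$ and $\psi=1$ are then integrable, so spatial cutoffs can be removed. Thus (4.7), (4.8) and Lemma 8 remain valid, and $\|\rho-B_R\|_1\le C/R$. Now use (4.3), and undo the bounded translation $X(t)$ at a cost $O(1/L)$. ∎

From here on the data have compact support.

## 5. From moments to the vacuum boundary

Integral estimates alone do not exclude a thin layer of gas running ahead of the front. The next lemma does. It rests on the identity $\mathcal L(x+\xi)=\theta cs$, whose right side has mean zero.

**Lemma 9.** *There is $\epsilon_0(\gamma)>0$ with the following property. Let $t_0<t_1$ be regular times, $T=t_1-t_0$ and $\ell>0$. Suppose that $|u|+\rho^\theta\le\ell$ on $[t_0,t_1]\times\mathbb R$, that $\rho(t_0,x)=0$ for $x>x_0$, and that*
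$$T\Big(\int_{t_0}^{t_1}\!\!\int_{x_0}^\infty\rho^\gamma\Big)^{\gamma-1}\le\epsilon_0\,\ell^{3\gamma-1}.$$
*Then $\rho(t_1,x)=0$ for almost every $x>x_0+3\ell$.*

*Proof.* By translation and (2.2), take $x_0=0$ and $\ell=1$. For $j\ge0$ put
$$k_j=2-2^{-j},\qquad\Omega_j=\{t_0<t<t_1,\ \rho>0,\ x+u+c>k_j\},\qquad A_j=\iint_{\Omega_j}\rho^\gamma .$$
Since $\Omega_0\subset\{x>0\}$, we have $TA_0^{\gamma-1}\le\epsilon_0$.

*Two entropies.* Fix a convex $g\in C^2$ that vanishes on $(-\infty,0]$, is positive on $(0,\infty)$, and is affine on $[1,\infty)$. The functions $G_1(\tau)=g(\tau)$ and $G_2(\tau)=\tau g(\tau)$ are nonnegative and convex, with bounded second derivatives. Set
$$\tau(s)=2^j(x+u+cs-k_j),\qquad\eta_i=\langle G_i(\tau)\rangle,\qquad q_i=\langle aG_i(\tau)\rangle .$$
Then $\eta_i(t_0)=0$. The source term in Lemma 3 is $2^j\theta\rho c\int sG_i'(\tau(s))\,d\nu$. It vanishes outside $\Omega_j$. Since $\int s\,d\nu=0$, we may subtract $G_i'(\tau(0))$ from $G_i'(\tau(s))$, which gives
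$$\partial_t\eta_i+\partial_xq_i\le\Sigma:=C4^j\rho^\gamma\mathbf 1_{\Omega_j}.$$
Consequently
$$\sup_t\int\eta_i\,dx\le C4^jA_j.\tag{5.1}$$

*Interaction.* Consider the classical interaction functional
$$W=\iint_{x<x'}\eta_2(t,x)\eta_1(t,x')\,dx\,dx'\ge0.$$
Because $\eta_i\ge0$,
$$\dot W+\int(q_2\eta_1-q_1\eta_2)\,dx\le\int\Sigma\,dx\int(\eta_1+\eta_2)\,dx .$$
To justify this, extend all functions by zero to $t<t_0$ and mollify in $(t,x)$. They are bounded and compactly supported, so the products converge. Integrating in time gives
$$\iint(q_2\eta_1-q_1\eta_2)\le C16^jA_j^2.\tag{5.2}$$

*Lower bounds.* Symmetrizing in $s$ and $s'$,
$$q_2\eta_1-q_1\eta_2=2^{j-1}\theta\rho^{\gamma+1}\iint(s-s')^2g(\tau(s))g(\tau(s'))\,d\nu(s)d\nu(s')\ge0 .$$
On $\Omega_{j+1}$ we have $\tau(1)>\frac12$. As $c\le1$, it follows that $\tau(s)\ge\frac14$ for $s\ge1-2^{-j-2}$. The density of $\nu$ is comparable to a power of $1-s$ there. Hence, on $\Omega_{j+1}$,
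$$\eta_1\ge C^{-j-1}\rho,\qquad q_2\eta_1-q_1\eta_2\ge C^{-j-1}\rho^{\gamma+1}.$$

*Iteration.* Hölder's inequality, (5.1) and (5.2) now give
$$A_{j+1}\le\Big(\iint_{\Omega_{j+1}}\rho^{\gamma+1}\Big)^{1-1/\gamma}\Big(\iint_{\Omega_{j+1}}\rho\Big)^{1/\gamma}\le C^{j+1}T^{1/\gamma}A_j^{2-1/\gamma}.$$
Thus $Z_j=T^{1/(\gamma-1)}A_j$ satisfies $Z_{j+1}\le C^{j+1}Z_j^{2-1/\gamma}$. Since $2-1/\gamma>1$, we have $Z_j\to0$ if $\epsilon_0$ is small.

So $x+u+c\le2$, and hence $x\le3$, almost everywhere on $\{\rho>0\}$ for $t_0<t<t_1$. The bound on the support passes to the regular time $t_1$. ∎

Write $\|Y\|_*=\max_{[x_-(t),x_+(t)]}|Y(t,\cdot)|$ and $N=\frac{3\gamma-1}{\gamma-1}$.

**Proposition 10.** *Let $n\ge2$ and $0<\beta\le\frac12$. If $\int\rho|Y|^n\le C(Rt^{-\beta})^n$ for large $t$, then for large $t$*
$$\|Y\|_*\le C'Rt^{-\beta'},\qquad\beta'=\frac{n\beta}{n+N}.$$

*Proof.* Fix a large regular time $t$. Write $R=R(t)$ and $\ell=C_1Rt^{-\beta'}$, with $C_1$ large. Constants $C$ below do not depend on $C_1$.

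By (3.3), there is a fixed small $\kappa>0$ such that $\rho(t_0)$ is supported in $[-R,R]$ for regular $t_0\in(\kappa t,2\kappa t)$. Fix such a $t_0$. On $[t_0,t]$, (3.3) also gives
$$|u|+\rho^\theta\le\ell,\qquad\rho^{\gamma-1}\le CR^2/t .$$
By Chebyshev's inequality, at times in $[t_0,t]$ the set $\{|Y|>\ell\}$ has mass at most
$$\mu=CC_1^{-n}t^{-(\beta-\beta')n}=CC_1^{-n-N}(\ell/R)^N.\tag{5.3}$$
Since $R(\cdot)$ is increasing, this set contains $\{x>R+\ell\}$. Therefore
$$t\Big(\int_{t_0}^t\!\int_{R+\ell}^\infty\rho^\gamma\Big)^{\gamma-1}\le Ct(R^2\mu)^{\gamma-1}\le CR^{3\gamma-1}\mu^{\gamma-1}\le\epsilon_0\ell^{3\gamma-1}$$
if $C_1$ is large. Lemma 9 gives $x_+(t)\le R+4\ell$.

Suppose that $Y(t,x_1)>6\ell$ at some $x_1\le x_+(t)$. Then $y_1=y(t,x_1)<1-2\ell/R$. Points with label in $(y_1,y_1+\ell/R)$ lie to the right of $x_1$, so $Y>5\ell$ there. Their mass is
$$\int_{y_1}^{y_1+\ell/R}b\ge C^{-1}(\ell/R)^{\gamma/(\gamma-1)}\ge C^{-1}(\ell/R)^N .$$
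This contradicts (5.3) for large $C_1$. The bound $Y\ge-6\ell$ follows by reflection. ∎

By (4.8), the hypothesis holds with $n=2$ and $\beta=\alpha$. Hence there is $\delta\in(0,\frac12)$ such that
$$\|Y\|_*\le CRt^{-\delta}.\tag{5.4}$$

## 6. The sharp rate: proof of Theorem 1(c) and (d)

Estimate (5.4) lets us use the spectral gap of the linearized problem, even though $r$ need not be pointwise close to $1$. The link is the following inequality. For small $\epsilon$, all $|\tau|\le\epsilon$ and all $r\ge0$,
$$2\gamma|\tau||r-1|\le(r^\gamma-1)(r-1)+\gamma(1+C\epsilon)\tau^2r.\tag{6.1}$$
If $|r-1|\ge2\gamma\epsilon$, this follows from $(r^\gamma-1)(r-1)\ge(r-1)^2$. Otherwise $r\ge1-C\epsilon$ and $(r^\gamma-1)(r-1)\ge\gamma(1-C\epsilon)(r-1)^2$, and Young's inequality applies.

**Lemma 11.** *For large $t$, $\ D\ge\gamma\alpha(1-Ct^{-\delta})I/t$.*

*Proof.* We first recall the sharp Poincaré inequality for the weight $b$. Let $f$ be smooth with $\int bf=0$. By Cauchy–Schwarz,
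$$\int bf^2\le\frac1M\iint_{y_1<y_2}b(y_1)b(y_2)(y_2-y_1)\int_{y_1}^{y_2}f'(y)^2dy\,dy_1dy_2=\frac1\alpha\int p(b)f'^2.\tag{6.2}$$
The equality holds because
$$\frac1M\iint_{y_1<y<y_2}b(y_1)b(y_2)(y_2-y_1)\,dy_1dy_2=\int_y^1y'b(y')\,dy'=\frac{p(b(y))}\alpha .$$

Let $Q(x)=\int_x^\infty\rho Y$. It is constant on vacuum intervals, so it is also a function of $y$. Our centring gives $\int\rho Y=0$. For smooth $f$ we have $\int Qf'\,dy=\int\rho Yf(y)\,dx$, so (6.2) and duality give
$$\int_{-1}^1\frac{Q^2}{p(b)}\,dy\le\frac I\alpha .$$
Moreover $|Q|\le\|Y\|_*\int_{|y|}^1b\le C\|Y\|_*\,p(b(y))$.

On $(x_-,x_+)$ define $\tau=\alpha Q/(Rp(b(y)))$. By (5.4), $|\tau|\le Ct^{-\delta}$. Since $I=\int QY_x\,dx$ and $r\,dx=R\,dy$,
$$\int\bar p\,\tau(1-r)\,dx=\frac{\alpha I}S,\qquad\int\bar p\,\tau^2r\,dx=\frac{\alpha^2}S\int\frac{Q^2}{p(b)}dy\le\frac{\alpha I}S .$$
Multiply (6.1) by $\bar p$ and integrate. This gives $D\ge\gamma\alpha(1-Ct^{-\delta})I/S$. Finally, $S=t+O(\log t)$. ∎

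By Young's inequality and Lemma 11, for large $t$,
$$F\le(1+t^{-1/2})I+(t^{1/2}+2)K+4D\le\frac t{\gamma\alpha}(1+Ct^{-\delta})(K+D).$$
So (4.7) gives $\dot F\le-2\gamma\alpha(1-Ct^{-\delta})F/t$. Since $\gamma\alpha=1-\alpha$, integration and (4.8) yield
$$F+I+tE\le Ct^{2\alpha-2}\le C(R/t)^2.\tag{6.3}$$

Lemma 8 now gives $\|\rho-B_R\|_1\le C/t$. Together with (4.3), this proves (c). For (d), write
$$u-\frac{\alpha x}t=v+\Big(\dot R-\frac{\alpha R}t\Big)y-\frac{\alpha Y}t$$
and use (4.2) and (6.3). In both statements, replacing $X(t)$ by $x_*$ causes an exponentially small error. ∎

## 7. Higher moments: proof of Theorem 1(b)

Fix an even integer $n\ge4$. Constants may now depend on $n$.

**Lemma 12.** *For every $A>0$ and all sufficiently large $t$,*
$$A\int\rho Y^n\le t\int Y^{n-2}\mathfrak d+C_A(R/t)^n .$$

*Proof.* By (4.1), $b=(1+\theta/\gamma)(1-y^2)b-\alpha^{-1}(yp(b))'$. Multiply by $Y^ny_x$ and integrate by parts in $x$:
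$$\int\rho Y^n\le2\int\rho(1-y^2)Y^n+\frac{nS}\alpha\int Y^{n-2}\,\bar p\,\frac{|Y|}R\,|r-1| .$$
Apply (6.1) with $\tau=A'Y/R$, where $A'$ is a large constant. This is allowed for large $t$, by (5.4). By (4.4), $Sr\bar p/R^2=\frac{\theta\alpha}\gamma(1-y^2)\rho$. Choosing $A'$ in terms of $A$ and $n$, we get
$$\int\rho Y^n\le\frac t{2A}\int Y^{n-2}\mathfrak d+C_A'\int\rho(1-y^2)Y^n.\tag{7.1}$$

Choose $\eta\in(0,1)$ with $C_A'\eta\le\frac12$. The part of the last integral where $1-y^2<\eta$ is absorbed by the left side. It remains to show that $|Y|\le C_\eta R/t$ on the interval $J=\{x:1-y^2\ge\eta\}$.

This interval has length at most $CR$. On it,
$$h\ge C_\eta^{-1}R^{-\gamma}\min(|r-1|,|r-1|^2).$$
By (6.3), $R^\gamma E\le CR/t^2$. Hence
$$\int_J|Y_x|=\int_J|r-1|\le C_\eta\Big(R^\gamma E+\sqrt{R\cdot R^\gamma E}\Big)\le C_\eta R/t .$$
The interval $J$ carries a fixed positive mass, and $I\le C(R/t)^2$. So $|Y|\le C_\eta R/t$ at some point of $J$, and therefore on all of $J$. ∎

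By the barrier estimate (3.3), $|v|\le Ct^{\alpha-1/2}$. Put $\ell(t)=C_2t^{\alpha-1/2}$, a decreasing function. If $C_2$ is large, Young's inequality gives
$$n^2(n-2)|Y|^{n-3}|v|\le Y^{n-2}+\ell^{n-2}.\tag{7.2}$$
Define
$$F_n=\int\big(\rho Y^n+n\rho Y^{n-1}v+n^2Y^{n-2}\mathcal E\big)+\ell^{n-2}F,\qquad D_n=\int Y^{n-2}(\rho v^2+\mathfrak d).$$
Use (4.5) with $\phi=Y^n$, (4.6) with $\psi=n^2Y^{n-2}$, and (4.7). Since $|\mathcal E-\mathfrak d|\le\rho v^2+\mathfrak d$, estimate (7.2) gives
$$\dot F_n\le-nD_n+\big[D_n+\ell^{n-2}(K+D)\big]-2\ell^{n-2}(K+D)\le-D_n .$$

Next, $|nY^{n-1}v|\le\frac12Y^n+\frac{n^2}2Y^{n-2}v^2$, and $0\le F\le C\ell^2$ by (6.3). Therefore
$$\tfrac12\int\rho Y^n\le F_n\le\tfrac32\int\rho Y^n+n^2D_n+C\ell^n .$$
Lemma 12 with $A=3n$ gives $F_n\le\frac tnD_n+C\ell^n$ for large $t$. Thus $\frac d{dt}(t^nF_n)\le Ct^{n-1}\ell^n$. Integrating,
$$\int\rho Y^n\le2F_n\le C\ell^n\le C(Rt^{-1/2})^n .$$

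Apply Proposition 10 with $\beta=\frac12$ and $n$ large. For every $\varepsilon>0$ it gives
$$\|Y\|_*\le C_\varepsilon t^{\alpha-1/2+\varepsilon}.$$
By (4.2), $R-L=O(t^{\alpha-1}\log t)$, and we have $X-x_*=O(e^{-t})$. In the original frame, therefore,
$$\max_{[x_-(t),\,x_+(t)]}|x-x_*-L(t)y(t,x)|\le C_\varepsilon t^{\alpha-1/2+\varepsilon},\qquad\alpha-\frac12=-\frac{\gamma-1}{2(\gamma+1)} .$$
At $x=x_\pm(t)$ we have $y=\pm1$, and $y$ is constant on each vacuum interval. This proves (b) for large $t$. On bounded time intervals, all assertions of Theorem 1 follow from (3.3) by enlarging the constants. ∎
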